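# Generic potentials in dimension three are determined by their scattering resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse resonance problem for $-\Delta+V$ on $\mathbb R^3$. We prove that a generic smooth real potential supported in a given ball is determined by its resonances, up to an isometry, among all real bounded compactly supported potentials. No symmetry, analyticity or smallness is assumed. The proof adds to a given potential a small highly oscillatory perturbation, whose cubic contribution to the heat trace is as large as its quadratic contribution permits. Any potential with the same resonances must then contain a perturbation of the same kind, and this reveals its values on a prescribed finite configuration of points.

## 1. Introduction

Let $V$ be a real bounded compactly supported function on $\mathbb R^3$ and $P_V=-\Delta+V$. The resolvent $(P_V-\lambda^2)^{-1}:L^2_{\rm comp}\to H^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}\lambda\gg1$ to $\mathbb C$, and its poles are the resonances of $V$; see [DZ]. If $\iota$ is a Euclidean isometry, then $V$ and $V\circ\iota$ have the same resonances. The inverse resonance problem asks whether this is the only ambiguity. We give a positive answer for generic $V$.

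### 1.1. Main results

Fix an open ball $B\subset\mathbb R^3$. Let $\mathcal V$ be the Fréchet space of real functions in $C^\infty(\mathbb R^3)$ supported in $\overline B$.

**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal V$ with the following property. If $V\in\mathcal G$ and a real bounded compactly supported potential $\widetilde V$ has the same resonances as $V$, with multiplicities, then $\widetilde V=V\circ\iota$ for an isometry $\iota$ of $\mathbb R^3$.*

Nothing is assumed about the size or the support of $\widetilde V$. The resonances enter only through the heat trace. With the normalizations of §1.4, define $Z_V$ by
$$\operatorname{Tr}\big(e^{-tP_V}-e^{-tP_0}\big)=(\pi/t)^{3/2}\big(-t\widehat V(0)+t^2Z_V(t)\big),\qquad t>0 .$$

**Theorem 2.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal V$ such that if $V\in\mathcal G$, $\widetilde V\in C_0^\infty(\mathbb R^3,\mathbb R)$ and $Z_{\widetilde V}=Z_V$, then $\widetilde V=V\circ\iota$ for an isometry $\iota$.*

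Both theorems follow from a statement about highly oscillatory perturbations. For $\Lambda\in\mathbb N$, let $\mathcal K_\Lambda$ be the set of real potentials supported in $\{|x|\le\Lambda\}$ with $H^{100}$ norm at most $\Lambda$. It is compact in $H^2$.

**Theorem 3.** *Let $V_0\in\mathcal V$, and let $x_1,\dots,x_m\in B$ be such that the numbers $V_0(x_i)$ are nonzero and distinct. Let $\varphi\in\mathcal V$ equal $1$ near these points. There are real Schwartz functions $W_1,\dots,W_m$, with Fourier transforms supported in $\{1<|\xi|<1.01\}$, such that for every integer $N\ge200$ the potentials*
$$V_h(x)=V_0(x)+h^{N-2}\varphi(x)\sum_{i=1}^mW_i\Big(\frac{x-x_i}h\Big)\tag{1.1}$$
*have the following property. Suppose that, along a sequence $h\to0$, potentials $\widetilde V_h\in\mathcal K_\Lambda$ satisfy $Z_{\widetilde V_h}=Z_{V_h}$ and converge uniformly to $\widetilde V_0$. Then there is an isometry $\iota$ with $\widetilde V_0(\iota x_i)=V_0(x_i)$ for all $i$.*

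We do not decide whether every real potential is determined by its resonances. The restriction to dimension three comes from §4.5, where a term of size $h^{(d-1)/2}$ has to dominate an error $o(h)$.

### 1.2. Relation with existing work

On the half-line, resonances determine the potential [K1]. On the line they do not [Z1, K2]. For complex potentials in dimension three they do not either, since Christiansen [Ch] found nonzero ones without resonances.

Much less is known for real potentials in higher dimensions; see the surveys [DH2, Z2]. Smith and Zworski [SZ] proved that resonances recognize the zero potential, and that the heat trace recognizes smoothness. Hislop and Wolf [HW] proved compactness of isoresonant sets, following Brüning [Br]. Datchev and Hezari [DH1] proved uniqueness for a class of monotone radial potentials, from the resonances of $-h^2\Delta+V$ as $h\to0$. For generic potentials, the results we know concern the number of resonances [CH, Cu]. To our knowledge, uniqueness was not known for any dense set of potentials in a dimension greater than one. Generic spectral determination is known in some finite-dimensional or analytic settings [W, ERT].

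Our starting point is Drouot's analysis [Dr] of highly oscillatory potentials, which extends [DVW]. He expands traces into products of oscillating modes. Sequences of frequencies with nonzero sum interfere destructively, and the constructive ones produce an expansion with an effective potential. He works at fixed energy, where the leading constructive sequences are the pairs $(k,-k)$. We use the same separation at energies comparable to the square of the frequency. There, constructive triples contribute at an energy that the pairs do not reach.

In quantum field theory this effect is the anomalous threshold of the triangle diagram [KSW]. Fourier formulas for the heat trace like Lemma 2.1 appear in [BS], and the compactness argument of the appendix is that of [BL, L].

### 1.3. Plan of the paper

In §2 we write the heat trace as a sum over closed polygons in frequency space. In §3 we deduce Theorems 1 and 2 from Theorem 3. Section 4 proves Theorem 3. The appendix treats the variational problem that defines the $W_i$.

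### 1.4. Notation

- $\widehat f(\xi)=(2\pi)^{-3}\int f(x)e^{-ix\xi}dx$ and $D=-i\partial$.
- $|f|_2=\|\widehat f\|_{L^2}$, with inner product $\langle\cdot,\cdot\rangle$, and $|f|_{\mathcal W}=\|\widehat f\|_{L^1}\ge|f|_\infty$. Functions of the space variable are real.
- $\int_{\Sigma\xi=0}$ is the integral over $\xi_1+\dots+\xi_n=0$ with respect to $d\xi_1\cdots d\xi_{n-1}$.
- $\mathcal S_n=\{v\in[0,1]^n:\sum v_j=1\}$, with the measure $dv_1\cdots dv_{n-1}$.
- A function $\zeta\ge0$ is *flat* if $|\zeta^{(j)}|\le C_{j,\gamma}\zeta^{1-\gamma}$ for all $j$ and all $\gamma\in(0,1)$. The usual cutoffs built from $e^{-1/x}$ are flat.
- Remainders in identities between functions are measured in $L^2$.

## 2. Preliminaries on the heat trace

### 2.1. A series over polygons

Vectors $\xi_1,\dots,\xi_n$ with sum zero are the edges of a closed polygon with vertices $p_j=\xi_1+\dots+\xi_j$. For $v\in\mathcal S_n$, let
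$$\sigma=\sum_jv_j\Big|p_j-\sum_iv_ip_i\Big|^2$$
be the variance of the vertices. For a smooth function $g$ and $n\ge2$, set
$$I_n[g](f_1,\dots,f_n)=\frac1n\int_{\Sigma\xi=0}\Big(\int_{\mathcal S_n}g^{(n-2)}(\sigma)\,dv\Big)\prod_j\widehat f_j(\xi_j),$$
and $I_n[g](f)=I_n[g](f,\dots,f)$. This form is invariant under cyclic permutations. By Young's inequality, for any $i\ne j$,
$$|I_n[g](f_1,\dots,f_n)|\le\frac1{n!}\sup_{[0,\infty)}|g^{(n-2)}|\;|f_i|_2|f_j|_2\prod_{l\ne i,j}|f_l|_{\mathcal W}.\tag{2.1}$$

**Lemma 2.1.** *If $V$ has compact support and $|V|_{\mathcal W}<\infty$, then $Z_V(t)=\sum_{n\ge2}I_n[e^{-t\bullet}](V)$.*

*Proof.* Duhamel's formula and the cyclicity of the trace give
$$\operatorname{Tr}(e^{-tP_V}-e^{-tP_0})=\sum_{n\ge1}\frac{(-t)^n}n\int_{\mathcal S_n}\operatorname{Tr}\prod_{j=1}^n\big(e^{-tv_jP_0}V\big)\,dv .$$
The last trace is the integral of $\prod\widehat V(\xi_j)\exp(-t\sum v_j|p+p_j|^2)$ over $p\in\mathbb R^3$ and over closed polygons. The integral of the exponential in $p$ is $(\pi/t)^{3/2}e^{-t\sigma}$. ∎

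By (2.1), the series extends $Z_V$ continuously to $\operatorname{Re}t\ge0$, holomorphically in the interior. Moreover $Z_V(t)$ is continuous in $V\in H^2$, and $Z_V(0)=|V|_2^2/2$.

Fix an integer $n_0\ge3$ and write $I[g]=\sum_{n=2}^{n_0}I_n[g]$.

**Lemma 2.2.** *Let $V,\widetilde V$ be as in Lemma 2.1, with $L^2$ norms at most $1$, $\mathcal W$ norms at most $\alpha$, and $Z_V=Z_{\widetilde V}$. If $g$ and all its derivatives are bounded, then*
$$|I[g](V)-I[g](\widetilde V)|\le C\alpha^{n_0-1}|g^{(n_0-1)}|_\infty,$$
*where $C$ depends only on $n_0$.*

*Proof.* Let $\psi$ be a Schwartz function on $\mathbb R$ with integral $1$, vanishing moments of positive order, and Fourier transform supported in $[-1,1]$. Put $\psi_\alpha=\alpha^{-1}\psi(\cdot/\alpha)$ and $g_1=g*\psi_\alpha$.

The identity $Z_V=Z_{\widetilde V}$ extends to imaginary $t$. Hence $\sum_{n\ge2}I_n[G]$ takes the same value on $V$ and $\widetilde V$ whenever $G$ is a translate of $\psi_\alpha$. Bernstein's inequality gives $\|\psi_\alpha^{(k)}\|_{L^1}\le C\alpha^{-k}$, so we may integrate over the translates and take $G=g_1$.

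The functions $g_1^{(n-2)}$ for $n>n_0$, and $(g-g_1)^{(n-2)}$ for $n\le n_0$, are bounded by $C\alpha^{n_0+1-n}|g^{(n_0-1)}|_\infty$. This follows from Bernstein's inequality in the first case and from Taylor's formula in the second. We conclude with (2.1). ∎

### 2.2. Polygons with few long edges

Mark $k$ edges of the polygon, and let $\ell$ be the total length of the others. If $k\le1$, all vertices lie within $\ell$ of each other, so
$$\sigma\le\ell^2 .\tag{2.2}$$

If $k\ge2$, the marked edges separate the vertices into $k$ groups, of sizes $n_1,\dots,n_k$. Write $v=(s_1v^1,\dots,s_kv^k)$ with $s\in\mathcal S_k$ and $v^i\in\mathcal S_{n_i}$. Let $\bar p_i$ and $\alpha_i\le\ell^2$ be the mean and the variance of the $i$-th group for the weights $v^i$. Then
$$\sigma=\sum_{i<j}s_is_j|\bar p_i-\bar p_j|^2+\sum_is_i\alpha_i,\qquad dv=\prod_is_i^{n_i-1}\,ds\,dv^1\cdots dv^k .\tag{2.3}$$
The distance between consecutive means differs by at most $\ell$ from the length of the marked edge that joins the two groups.

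**Lemma 2.3.** *(i) Let $k=2$ and $\rho=|\bar p_1-\bar p_2|$. Assume that $g=0$ on $(-\infty,1/20]$, that $\ell^2<1/20$, and that the marked edges are longer than $2\ell$. Then*
$$\int_{\mathcal S_n}g^{(n-2)}(\sigma)\,dv=\iint\rho^{-1}\,\partial_{\alpha_1}^{n_1-1}\partial_{\alpha_2}^{n_2-1}\big[\Phi(\mu)\big]\,dv^1dv^2,$$
*where*
$$\Phi(\mu)=\int_{\mathbb R}g(\mu-y^2)\,dy,\qquad\mu=\frac{\rho^2}4+\frac{\alpha_1+\alpha_2}2+\frac{(\alpha_1-\alpha_2)^2}{4\rho^2}.$$

*(ii) Let $\xi_1,\xi_2,\xi_3$ form an acute triangle with area $\mathsf A$ and circumradius $\mathsf R$. If $g=0$ on $(-\infty,\max|\xi_j|^2/4]$, then*
$$\int_{\mathcal S_3}g'(\sigma)\,dv=\frac{\pi}{2\mathsf A}\,g(\mathsf R^2).$$

*Proof.* (i) By (2.3), $\sigma=\mu-\rho^2(s_1-s_*)^2$ with $s_*=\frac12+\frac{\alpha_1-\alpha_2}{2\rho^2}\in(0,1)$. For $s_1\notin[0,1]$ this expression is at most $\max\alpha_i<1/20$. Thus $\int_0^1g(\sigma)\,ds_1=\rho^{-1}\Phi(\mu)$. Now differentiate in $\alpha_1$ and $\alpha_2$.

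(ii) Put the origin at the circumcenter, which lies inside the triangle, and set $z=\sum v_jp_j$. Then $\sigma=\mathsf R^2-|z|^2$ and $dz=2\mathsf A\,dv$. Outside the triangle $\mathsf R^2-|z|^2\le\max|\xi_j|^2/4$, so we may integrate over the whole plane. ∎

### 2.3. Local forms

A *local form* is an expression $T(f_1,\dots,f_k)=\int_{\Sigma\xi=0}\mathfrak m(\xi)\prod\widehat f_j(\xi_j)$ with $k\ge3$ and $\mathfrak m\in C_0^\infty$. It is invariant under simultaneous translations and has the following properties.

- **(L1)** $|T|\le C\prod|f_j|_2$. Here $|f_k|_2$ may be replaced by $|\Pi f_k|_\infty$, for a suitable Fourier multiplier $\Pi$ with symbol in $C_0^\infty$.
- **(L2)** If two of the $f_j$ have supports at distance $\ell\ge1$, then $|T|\le C_p\ell^{-p}\prod|f_j|_2$ for every $p$.
- **(L3)** If one argument is fixed, another tends weakly to $0$, and the rest are bounded in $L^2$, then $T\to0$.
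- **(L4)** Moving a factor $U$ from one argument to another changes $T$ by at most $C\int|q||\widehat U(q)|\,dq\,\prod|f_j|_2$.

Indeed, the kernel of $T$ is a Schwartz function of the differences of its variables, which gives (L1) and (L2). For (L3), note that $\mathfrak m\widehat f_1$ is square integrable in $(\xi_2,\dots,\xi_k)$. For (L4), use that $\mathfrak m$ is Lipschitz.

## 3. Applications of Theorem 3

### 3.1. Determination by the heat trace

*Proof of Theorem 2.* Let $d(V,\widetilde V)=\inf_\iota|\widetilde V\circ\iota-V|_2$. Let $\mathcal F_\Lambda$ be the set of $V\in\mathcal V$ for which some $\widetilde V\in\mathcal K_\Lambda$ satisfies $Z_{\widetilde V}=Z_V$ and $d(V,\widetilde V)\ge1/\Lambda$. This set is closed, by compactness of $\mathcal K_\Lambda$. For compactly supported potentials, $d=0$ implies that they differ by an isometry. So it suffices to show that each $\mathcal F_\Lambda$ has empty interior, and to take $\mathcal G=\mathcal V\setminus\bigcup_\Lambda\mathcal F_\Lambda$.

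Suppose that $\mathcal F_\Lambda$ has interior points. The potentials that are constant on a given ball in $B$ form a closed proper subspace of $\mathcal V$. By Baire's theorem, some interior point $V_0$ is constant on no ball in $B$. Given $\eta>0$, we can then choose an $\eta$-dense set $x_1,\dots,x_m$ in $B$ on which $V_0$ takes distinct nonzero values.

The potentials (1.1) satisfy $\|V_h-V_0\|_{C^k}=O(h^{N-2-k})$. If $N$ is large, they belong to $\mathcal F_\Lambda$ for small $h$. Choose corresponding $\widetilde V_h\in\mathcal K_\Lambda$, and a sequence along which they converge in $H^2$ to some $\widetilde V_0\in\mathcal K_\Lambda$. Then $d(V_0,\widetilde V_0)\ge1/\Lambda$ and $Z_{\widetilde V_0}=Z_{V_0}$. In particular $|\widetilde V_0|_2=|V_0|_2$.

Theorem 3 gives $\iota$ with $|\widetilde V_0\circ\iota-V_0|\le C\eta$ on $B$, where $C$ depends only on $\Lambda$ and $V_0$. Hence
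$$\Lambda^{-2}\le|\widetilde V_0\circ\iota-V_0|_2^2=2\langle V_0-\widetilde V_0\circ\iota,V_0\rangle\le C'\eta .$$
This is false for small $\eta$. ∎

### 3.2. Determination by resonances

We use two known results, valid for real bounded compactly supported potentials on $\mathbb R^3$.

- The Poisson formula [DZ, §3.10]. On $\mathbb R\setminus\{0\}$, the distribution $2\operatorname{Tr}(\cos s\sqrt{P_V}-\cos s\sqrt{P_0})$ equals a constant plus $\sum e^{-i\lambda|s|}$. The sum runs over the nonzero resonances, with multiplicity.
- The theorem of Smith and Zworski [SZ]. The function $t^{3/2}\operatorname{Tr}(e^{-tP_V}-e^{-tP_0})$ is smooth on $[0,\infty)$ if and only if $V$ is smooth.

*Proof of Theorem 1.* Let $\mathcal G$ be as in Theorem 2. The wave traces of $V$ and $\widetilde V$ differ by a constant and an even distribution supported at $0$. Testing against $(4\pi t)^{-1/2}e^{-s^2/4t}$, we find that the heat traces differ by a linear combination of $1,t^{-1/2},t^{-3/2},\dots$

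For any bounded compactly supported potential, Duhamel's formula gives $Z(t)=O(1)$ as $t\to0$. It follows that $Z_V=Z_{\widetilde V}$, and that the heat traces differ by a multiple of $t^{-1/2}$. By [SZ], $\widetilde V$ is smooth, and Theorem 2 applies. ∎

## 4. Proof of Theorem 3

We begin with an outline. By Lemma 2.3, a pair of opposite frequencies of length about $1$ is seen at the energy $1/4$, and a nearly equilateral triangle at the energy $1/3$. The quadratic term is positive, and this forces $\widetilde V_h$ to oscillate in the same thin shells as $V_h$. The triangles made from these shells can then be measured separately.

We choose the perturbation so that certain cubic terms are maximal, given the quadratic ones. Maximizers concentrate at a point, so the oscillations of $\widetilde V_h$ concentrate too. The maximum depends, at order $h^2$, on the value of the slowly varying part at that point, and this determines the value. Finally, a wave shared between two points produces interference fringes, which determine their distance.

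### 4.1. Construction of the perturbation

We use three kinds of labels: *sensors* $i^+,i^-$, *anchors* $(i,j)$ and *rulers* $\{i,j\}$, where $i\ne j$. The labels $i^\pm$ and $(i,j)$ *belong to* $x_i$.

**Shells.** Attach to each label $a$ a number $\mu_a\in(0.25,0.255)$. A triangle whose edges satisfy $|\xi_j|^2/4\in(0.25,0.255)$ is acute, and has $\mathsf R^2\in(1/3,0.34)$. For such triangles $\mathsf R^2=\max_v\sigma$ increases with each side.

Let $\tau=abc$ be an unordered triple of labels, with repetitions allowed. The squared circumradius of the triangle with sides $2\sqrt{\mu_a},2\sqrt{\mu_b},2\sqrt{\mu_c}$ is an analytic function of the $\mu$'s. Where all the $\mu$'s are equal, its gradient is $4/9$ times the vector of multiplicities of $\tau$. So different triples give different functions, and we choose the $\mu_a$ so that they give different values.

Next fix $\beta>0$ so small that the following hold.

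- The intervals $E_a=[\mu_a-7\beta,\mu_a+7\beta]$ are disjoint and lie in $(0.25,0.255)$.
- The sets $\mathcal R_{abc}$ of values of $\mathsf R^2$, for triangles whose three numbers $|\xi_j|^2/4$ lie in $E_a,E_b,E_c$ respectively, are disjoint for different triples.

Let $\chi(s)=e^{-1/(1-s^2)}$ on $(-1,1)$ and $\chi=0$ elsewhere. For shifts $|t_a|\le5\beta$ to be chosen, put
$$\chi_a(\mu)=\chi\Big(\frac{\mu-\mu_a+t_a}\beta\Big),\qquad\Sigma_a=\{\xi:\chi_a(|\xi|^2/4)>0\},$$
$$X_a=|D|^{1/2}\chi_a(|D|^2/4),\qquad\dot X_a=|D|^{1/2}\chi_a'(|D|^2/4).$$

**Cubic forms.** For $\tau=a_1a_2a_3$ define the local form
$$T^t_\tau(f_1,f_2,f_3)=\int_{\Sigma\xi=0}\frac{e^{L_\tau(\mathsf R^2+t)}}{\mathsf A}\prod_{j=1}^3|\xi_j|^{1/2}\chi_{a_j}\big(|\xi_j|^2/4+t\big)\widehat f_j(\xi_j).$$
Here $L_\tau=\mp L$ if $\tau=aaa$ with $a=i^\pm$, and $L_\tau=0$ otherwise. We write $T_\tau$ and $\dot T_\tau$ for the value and the $t$-derivative at $t=0$.

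Let $\epsilon\in(0,1)$. For a sensor $a$, put $J_a^t(u)=T^t_{aaa}(u,u,u)$. For an anchor $a=(i,j)$, with $c=\{i,j\}$, put
$$J^t_a(u)=\max_f\Big(T^t_{aaa}(u,u,u)+\epsilon T^t_{aac}(u,u,f)-\frac\epsilon2|f|_2^2\Big).$$
At $t=0$ the maximum is attained at the function $f=Y_a(u)$ defined by $\langle Y_a(u),\cdot\rangle=T_{aac}(u,u,\cdot)$. Thus, dropping the superscript $t=0$,
$$J_a(u)=T_{aaa}(u,u,u)+\frac\epsilon2|Y_a(u)|_2^2 .$$
For sensors, all terms containing $\epsilon$ are to be omitted below. Finally let $M_a(t)=\sup_{|u|_2=1}J_a^t(u)>0$ and $M_a=M_a(0)$. The functions $M_a(t)$ are Lipschitz.

**Lemma 4.1.** *One can choose $L$ and the shifts $t_a$ so that every $M_a(t)$ is differentiable at $0$ for every rational $\epsilon$, and $\pm M'_{i^\pm}(0)>0$.*

*Proof.* Start with all $t_a=0$. Changing the shifts of the labels involved in $M_a$ by a common amount translates the function $M_a(t)$, up to a positive factor. For $(i,j)$, $(j,i)$ and $\{i,j\}$, almost every common shift is therefore suitable.

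Let $a$ be a sensor. The multiplier of $T^t_{aaa}$ is nonnegative, so the supremum may be taken over $\widehat u\ge0$. On the support of the multiplier, $|\mathsf R^2+t-\frac43\mu_a+\frac t3|\le\frac43\beta$. Hence
$$\Big|\log M_a(5\beta)-\log M_a(-5\beta)+\frac{10}3\beta L_{aaa}\Big|\le\frac83\beta L+C,$$
with $C$ independent of $L$. For large $L$, the difference $M_a(5\beta)-M_a(-5\beta)$ has the sign of $-L_{aaa}$. So does $M_a'(t)$ at some point of $(-5\beta,5\beta)$, and we take that point as $t_a$. ∎

A smooth function that touches $M_a(t)$ from below at $0$ has the same derivative there. Therefore every maximizer $u$ of $J_a$ on the unit sphere satisfies
$$\dot T_{aaa}(u,u,u)+\epsilon\dot T_{aac}(u,u,Y_a(u))=M_a'(0).\tag{4.1}$$

The next lemma is proved in the appendix. Given a center $y$, we write $\nu_u(R)=|1_{|\cdot-y|>R}\,u|_2^2$.

**Lemma 4.2.** *Let $a$ be a sensor or an anchor.*

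*(i) If $|u_k|_2=1$ and $J_a(u_k)\to M_a$, then a subsequence converges in $L^2$, after translations, to a maximizer.*

*(ii) If $|u|_2=1$ and $R,\ell\ge1$, then for any center and any $p$,*
$$\nu_u(R+\ell)\le C\big(M_a-J_a(u)\big)+C\nu_u(R)^{3/2}+C_p\ell^{-p},$$
*with constants independent of $\epsilon$.*

*(iii) Every maximizer has $\widehat u\in C_0^\infty$ and $|\widehat u(\xi)|\le C\chi_a(|\xi|^2/4)$. For small $\epsilon$ there is a maximizer $u_a^*$ with $\widehat{u_a^*}>0$ on $\Sigma_a$.*

*(iv) There is $c_0>0$ such that, for all small $\epsilon$, $T_{ssa}(u_s^*,u_s^*,u_a^*)\ge c_0$ whenever $s=i^+$ and $a$ belongs to $x_i$.*

*(v) For each $\eta>0$ there is $R_\eta$ such that the following holds for small $\epsilon$. If $|u|_2=1$ and $T_{aaa}(u,u,u)\ge T_{aaa}(u_a^*,u_a^*,u_a^*)-\epsilon$, then $\nu_u(R_\eta)\le\eta^2$ for some center.*

We fix a small $\eta$, and then a small rational $\epsilon$. The required smallness appears in §4.5. It involves only the constants in (ii), (iv), (L1) and (L2).

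Put $y_i=x_i/h$. For $a$ belonging to $x_i$, let $u_a^\circ=u_a^*(\cdot-y_i)$. For a ruler $c=\{i,j\}$, let
$$u_c^\circ=Y_{(i,j)}(u^\circ_{(i,j)})+Y_{(j,i)}(u^\circ_{(j,i)}).$$
Then $|\widehat{u_a^\circ}|\le C\chi_a(|\xi|^2/4)$ for every label. We define the $W_i$ by
$$w^\circ=\sum_aX_au_a^\circ=\sum_iW_i(\cdot-y_i),$$
grouping the terms according to their centers.

### 4.2. Destructive interaction and frequency localization

Put $\delta=h^N$ and $n_0=4N+14$, and fix $\kappa>0$ much smaller than $1/(Nn_0)$. Constants do not depend on $h$.

Let $V$ stand for either $V_h$ or $\widetilde V_h$. Both are bounded in $H^{100}$. When we need to distinguish them, objects attached to $\widetilde V_h$ carry a tilde. A quantity is *audible to order $h^p$* if its two values differ by $O(h^p)$.

Rescale by setting $\mathsf V(y)=h^2V(hy)$. Then $Z_{\mathsf V}(t)=hZ_V(h^2t)$, $|\mathsf V|_2\le1$ and $|\mathsf V|_{\mathcal W}\le Ch^2$. Lemma 2.2 gives
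$$|I[g](\mathsf V)-I[g](\widetilde{\mathsf V})|\le Ch^{2(n_0-1)}|g^{(n_0-1)}|_\infty .\tag{4.2}$$

Write $\mathsf V=U+\delta w$, where $\widehat U$ is the restriction of $\widehat{\mathsf V}$ to $|\xi|\le\kappa$. Let $\widehat{U_0}$ be its restriction to $|\xi|\le h^{3/4}$. The $H^{100}$ bound gives
$$|U|_{\mathcal W}\le Ch^2,\qquad\int|q||\widehat U|\le Ch^3,\qquad|U-U_0|_{\mathcal W}\le Ch^{26},\tag{4.3}$$
and $h^{-2}U(y)=V(hy)+o(1)$ uniformly. For $V_h$ we have $w=w^\circ+O(h^\infty)$ in every Sobolev norm.

**Lemma 4.3.** *For both potentials, $w$ is bounded in $H^4$. In particular $|w|_{\mathcal W}\le C$.*

*Proof.* Let $e(\lambda)$ and $\tilde e(\lambda)$ be the integrals over $|\xi|\ge\lambda$ of the squared moduli of the Fourier transforms of $\mathsf V$ and $\widetilde{\mathsf V}$. For $\lambda$ bounded below, $e(\lambda)\le C\delta^2\lambda^{-10}$.

Take $g=\zeta(\cdot/\lambda^2)$, where $\zeta\ge0$ vanishes on $(-\infty,1/16]$ and equals $1$ on $[1/8,\infty)$. Then $I_2[g](\widetilde{\mathsf V})\ge\tilde e(\lambda)/C$. By (2.2), only polygons with at least two edges longer than $\kappa_0\lambda$ contribute to $I[g]$, where $\kappa_0=1/(4n_0)$. So (2.1) and (4.2) give
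$$\tilde e(\lambda)\le Ce(\kappa_0\lambda)+C(h/\lambda)^2\,\tilde e(\kappa_0\lambda)+C(h/\lambda)^{2(n_0-1)} .$$
After $n_0$ iterations we get $\tilde e(\lambda)\le C\delta^2\lambda^{-10}$ for $\lambda\ge\kappa$. ∎

From now on every test function $g$ vanishes on $(-\infty,1/20]$. Expand $I[g](U+\delta w)$ by multilinearity. By (2.2), all terms with fewer than two factors $w$ vanish. We first study those with exactly two.

**Lemma 4.4.** *Let $\Phi$ be smooth, zero on $(-\infty,1/20]$ and constant on $[1,\infty)$, with $|\Phi^{(j)}|\le C_jh^{-12-j}$. Then*
$$Q[\Phi]=\int\frac{\Phi(|\xi|^2/4)}{|\xi|}|\widehat w(\xi)|^2d\xi+\sum_{l=1}^{n_0-2}Q_l$$
*is audible to order $h^{10}$. Here $Q_l$ is an integral of $\widehat w(\xi)\widehat w(\xi')\prod_{i=1}^l\widehat{U_0}(q_i)$ over $\xi+\xi'+\sum q_i=0$. Its multiplier vanishes for $|\xi|>3$ and is bounded by*
$$C\sup\Big\{|\Phi^{(j)}(\mu)|:\ 1\le j\le l,\ \big|\mu-|\xi|^2/4\big|\le Ch^{3/4}\Big\}.$$
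*For $l=1$ the multiplier is*
$$\int_0^1\frac{\Phi'(\mu)}\rho\Big(1+\frac\alpha{\rho^2}\Big)dv,\quad\text{where }\ \rho=|\xi+vq|,\ \ \alpha=v(1-v)|q|^2,\ \ 2\sqrt\mu=\rho+\frac\alpha\rho .\tag{4.4}$$

*Proof.* Set $g(\mu)=\pi^{-1}\int_{\mathbb R}\Phi'(\mu-y^2)\,dy$. Polar coordinates give $\int g(\mu-y^2)\,dy=\Phi(\mu)$. Moreover $|g^{(j)}|\le C_jh^{-13-j}$, so the right side of (4.2) is $O(\delta^4)$.

By (2.1), the terms with three or more factors $w$ are $O(\delta^3h^{-14})$. In those with two, replacing $U$ by $U_0$ costs $O(\delta^2h^{12})$. We evaluate the remaining terms by Lemma 2.3(i) and multiply by $2\delta^{-2}$. ∎

Decompose
$$w=w_{\rm low}+\sum_aw_a+w_{\rm out}$$
by restricting $\widehat w$ to $\{|\xi|<1/2\}$, to the shells $\Sigma_a$, and to the rest of $\mathbb R^3$. Let $\zeta_a$ be a flat cutoff supported in $E_a$ and equal to $1$ on $[\mu_a-6\beta,\mu_a+6\beta]$.

**Lemma 4.5.** *We have $|w_{\rm out}|_2=O(h^5)$. There are functions $u_a$, bounded in $L^2$, such that*
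$$w_a=X_au_a+\dot X_a(Uu_a)+O(h^{5/2})\tag{4.5}$$
*and $|u_a|_2^2$ is audible to order $h^{5/2}$. For $V_h$, $u_a=u_a^\circ+O(h^{1.9})$.*

*Proof.* In this proof, a function of $\mu$ also denotes the Fourier multiplier obtained by setting $\mu=|\xi|^2/4$.

1. Suppose that $\Phi\ge0$ is as in Lemma 4.4 and satisfies
$$|\Phi^{(j)}|\le C_jh^{-j/10}(1+\Phi).\tag{4.6}$$
Then $1+\Phi$ changes by a factor $1+o(1)$ over distances $O(h^{3/4})$. Put $|w|_\Phi^2=\int(1+\Phi)|\xi|^{-1}|\widehat w|^2$. The Cauchy–Schwarz inequality, (4.3) and (4.4) give $|Q_l|\le Ch^{1.9\,l}|w|_\Phi^2$ and
$$Q_1=\iint\widehat{U_0}(q)\frac{\Phi'(|\xi|^2/4)}{|\xi|}\widehat w(\xi)\widehat w(-\xi-q)\,d\xi\,dq+O(h^{2.8})|w|^2_\Phi .\tag{4.7}$$

2. Let $\Theta=(h^6+\sum_a\chi_a^2)^{-1}$. By flatness, $|\Theta^{(j)}|\le C_jh^{-j/10}\Theta$. If $\zeta$ is a flat cutoff, then $\zeta\Theta$ and $\zeta\Theta^2$ satisfy (4.6). For the derivatives falling on $\zeta$, use $\zeta^{1-\gamma}\Theta^2\le h^{-12\gamma}(1+\zeta\Theta^2)$ and the analogous bound for $\Theta$.

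   Take $\Phi=\zeta\Theta^2$, with $\zeta=0$ on $(-\infty,1/20]$ and $\zeta=1$ on $[1/16,\infty)$. For $V_h$ we have $|w|_\Phi\le C$, because $|\widehat{w^\circ}|\le C\sum\chi_a^2$. So $Q[\Phi]$ is bounded for both potentials. By step 1 and Lemma 4.3, $|w|_\Phi\le C$ for both. In particular $\int|\xi|^{-1}|\widehat{w_{\rm out}}|^2\le Ch^{12}$. Interpolation with the $H^4$ bound gives $|w_{\rm out}|_2=O(h^5)$.

3. Define
$$v_a=|D|^{-1/2}\Theta^{1/2}w_a,\qquad b_a=\chi_a\chi_a'\Theta\,v_a,\qquad u_a=v_a-U_0b_a .$$
By step 2, $|v_a|_2\le C$. On $\Sigma_a$ we have $\chi_a\chi_a'\Theta=-\Theta'/(2\Theta)$, so $|b_a|_2\le Ch^{-1/10}$.

   Apply step 1 to $\Phi=\zeta_a\Theta$. Only $w_a$ and $w_{\rm out}$ contribute to $Q[\Phi]$, and the terms containing $w_{\rm out}$ are $O(h^4)$. In (4.7), express $w_a$ through $v_a$. We may evaluate the factor $(|\xi|/\Theta)^{1/2}$ at $\xi$ instead of $\xi+q$, at the cost $O(h^{2.8})$. We obtain
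$$Q[\zeta_a\Theta]=|v_a|_2^2-2\langle U_0b_a,v_a\rangle+O(h^{2.8})=|u_a|_2^2+O(h^{2.8}).$$

4. On $\Sigma_a$ we have $0\le\Theta^{-1/2}-\chi_a\le h^3$, so $w_a=X_av_a+O(h^3)$. Flatness gives $(1-\chi_a^2\Theta)|\chi_a'|\le Ch^{3/2}$ there, so $X_ab_a=\dot X_av_a+O(h^{3/2})$. By (4.3), the commutators of $U_0$ with $X_a$ and $\dot X_a$ have norm $O(h^3)$. Hence
$$X_av_a-X_au_a=U_0X_ab_a+O(h^{2.9})=\dot X_a(Uu_a)+O(h^{2.9}),$$
which proves (4.5).

   For $V_h$, $v_a=\chi_a\Theta^{1/2}u_a^\circ+O(h^\infty)$. This is $u_a^\circ+O(h^3)$, because $|\widehat{u_a^\circ}|\le C\chi_a$. ∎

### 4.3. Constructive interaction of three waves

**Lemma 4.6.** *For all labels $a,b,c$, the quantity*
$$S_{abc}=T_{abc}(u_a,u_b,u_c)+\dot T_{abc}(Uu_a,u_b,u_c)$$
*is audible to order $h^{5/2}$.*

*Proof.* In this proof $g$ is independent of $h$, is bounded together with its derivatives, and vanishes on $(-\infty,0.28]$.

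1. We compute the terms of $I[g]$ with at least three factors $w$. Those with four or more are $O(\delta^4)$. Those with three, one of which is $w_{\rm out}$, are $O(\delta^3h^5)$.

   Suppose that one of the three is $w_{\rm low}$ and none is $w_{\rm out}$. The marked edges then have lengths at most $1/2$, $1.01$ and $1.01$. By (2.3),
$$\sigma\le\max_{0\le s\le1}\Big(\frac{s^2}{16}+1.01^2s(1-s)\Big)+O(n_0\kappa)<0.28,$$
so these terms vanish. We may thus replace $w$ by $\bar w=\sum_aw_a$.

   Terms with two or more factors $U$ are $O(\delta^3h^4)$. In the term with one, we may replace $U$ by $U_0$ and set its frequency to zero in the multiplier, at the cost $O(\delta^3h^3)$. The multiplier becomes $\int_{\mathcal S_3}s_1g''(\sigma)\,ds$, where $s_1$ is the weight of the doubled vertex. By (L4) and cyclic symmetry we may replace $s_1$ by $1/3$. Altogether, the terms with at least three factors $w$ add up to
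$$\delta^3\Big(I_3[g](\bar w)+I_3[g'](U_0\bar w,\bar w,\bar w)+O(h^3)\Big).\tag{4.8}$$
By Lemma 2.3(ii), these two forms have the multipliers $\pi g(\mathsf R^2)/(6\mathsf A)$ and $\pi g'(\mathsf R^2)/(6\mathsf A)$, with $\mathsf R^2\in(1/3,0.34)$.

2. Let $\mathcal E(\mu)=\int_{|\xi|^2/4\ge\mu}|\widehat w|^2$. We claim that
$$\mathcal E(0.3)\le C\delta h^3.\tag{4.9}$$
For $V_h$ we even have $\mathcal E(0.28)=O(h^\infty)$.

   Put $\omega=1/(100N)$ and $\lambda_j=0.28+j\omega$ for $0\le j\le N+2$. Choose $g_j\ge0$ that vanishes on $(-\infty,\lambda_j+\omega/3]$ and on $[0.31,0.35]$, is positive on $(\lambda_j+\omega/3,0.3]$, and equals $1$ on $[0.4,\infty)$. For $g_j$, the expression (4.8) is $O(\delta^3h^3)$.

   The multiplier of $I_2[g_j]$ is $\frac12\int_0^1g_j(s(1-s)|\xi|^2)\,ds$. It is nonnegative, and bounded below on $\{|\xi|^2/4\ge\lambda_j+\omega\}$. By (2.3) and the choice of $\kappa$, the terms with exactly two factors $w$ involve only frequencies of $w$ with $|\xi|^2/4\ge\lambda_j$. Those that contain $U$ are therefore at most $Ch^2\delta^2\mathcal E(\lambda_j)$.

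   It follows that $I[g_j]=O(\delta^3h^3)$ for $V_h$. By (4.2) the same holds for $\widetilde V_h$, and so
$$\widetilde{\mathcal E}(\lambda_{j+1})\le Ch^2\widetilde{\mathcal E}(\lambda_j)+C\delta h^3 .$$
Iterating proves (4.9).

3. Let $\tau=abc$. Choose $g\in C_0^\infty((0.32,0.35))$ equal to $e^{L_\tau\mu}$ near $\mathcal R_\tau$ and to $0$ near the sets $\mathcal R_{\tau'}$, $\tau'\ne\tau$. By (2.3) and (4.9), the terms with exactly two factors $w$ are $O(\delta^3h^3)$. So the bracket in (4.8) is audible to order $h^3$. Only the shells of $\tau$ contribute to it.

   Insert (4.5), and use (L4) to move $U$ to the first argument. The three terms containing $\dot X$ and the term containing $g'=L_\tau g$ are the four terms of the product rule for $\dot T_\tau$. The bracket is thus a fixed positive multiple of $S_\tau$, up to $O(h^{5/2})$. ∎

For sensors and anchors, $|u_a|_2$ tends to $1$ and is audible to order $h^{5/2}$. From now on we replace these $u_a$ by $u_a/|u_a|_2$. Lemma 4.6 remains true, and so does $u_a=u_a^\circ+O(h^{1.9})$ for $V_h$. Since $u_a^\circ$ is a critical point of $J_a$ on the unit sphere,
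$$J_a(u_a)=M_a+O(h^{3.8})\qquad\text{for }V_h .\tag{4.10}$$

### 4.4. Recovery of the values

We pass to subsequences whenever needed. If $\tilde u(\cdot+y)$ converges in $L^2$, where $y$ may depend on $h$, then
$$h^{-2}\widetilde U\tilde u=\widetilde V_0(hy)\,\tilde u+o(1).\tag{4.11}$$
This holds because $h^{-2}\widetilde U=\widetilde V_0(h\,\cdot)+o(1)$ uniformly and $\widetilde V_0$ is Lipschitz. The same statement holds for $V_h$, with $V_0$ in place of $\widetilde V_0$.

**Lemma 4.7.** *There are points $\tilde y_i$ such that $h\tilde y_i\to\tilde x_i$ and $\widetilde V_0(\tilde x_i)=V_0(x_i)$. Moreover, for some $R_0$ and some $c_1>0$ independent of $\epsilon$,*
$$|1_{|\cdot-\tilde y_i|\le R_0}\,\tilde u_a|_2\ge c_1\qquad\text{for all }a\text{ belonging to }x_i .\tag{4.12}$$

*Proof.* Let $a=i^\pm$. By Lemma 4.6, (4.1), (4.10) and (4.11),
$$J_a(\tilde u_a)+\dot T_{aaa}(\widetilde U\tilde u_a,\tilde u_a,\tilde u_a)=M_a+h^2V_0(x_i)M_a'(0)+o(h^2).$$
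In particular $J_a(\tilde u_a)\to M_a$. By Lemma 4.2(i), $\tilde u_a(\cdot+\tilde y_a)$ converges to a maximizer, for suitable $\tilde y_a$. The second term on the left is then $h^2\widetilde V_0(h\tilde y_a)M_a'(0)+o(h^2)$. Since $J_a\le M_a$, Lemma 4.1 gives
$$\pm\big(\widetilde V_0(h\tilde y_{i^\pm})-V_0(x_i)\big)\ge-o(1).\tag{4.13}$$

Let $s=i^+$ and $\tilde y_i=\tilde y_s$. For $a$ belonging to $x_i$, Lemmas 4.2(iv) and 4.6 give $T_{ssa}(\tilde u_s,\tilde u_s,\tilde u_a)\ge c_0-o(1)$. By (L1), (L2) and the convergence of $\tilde u_s(\cdot+\tilde y_i)$, the part of $\tilde u_a$ outside a large ball about $\tilde y_i$ contributes at most $c_0/4$. This proves (4.12).

Taking $a=i^-$ in (4.12), we see that $\tilde y_{i^-}-\tilde y_i$ is bounded. Then (4.13) gives $\widetilde V_0(h\tilde y_i)\to V_0(x_i)\ne0$. As $\widetilde V_0$ has compact support, $h\tilde y_i$ is bounded, and a subsequence converges. ∎

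The points $\tilde x_i$ are distinct, because the values $V_0(x_i)$ are.

### 4.5. Recovery of the distances

Fix $i\ne j$, and let $a=(i,j)$, $b=(j,i)$, $c=\{i,j\}$. For $s\in\{a,b\}$ we write $x_s,\tilde y_s$, and so on, for the points attached to the index to which $s$ belongs. We abbreviate $Y_s=Y_s(u_s)$.

**Lemma 4.8.** *We have $\tilde w_c=F_a+F_b+o(h)$, where $F_s$ is supported within distance $3h^{-2/3}$ of $\tilde y_s$ and $F_s(\cdot+\tilde y_s)$ converges in $L^2$.*

*Proof.* 1. Define
$$\mathcal J=\sum_{s=a,b}\Big(T_{sss}(u_s,u_s,u_s)+\epsilon T_{ssc}(u_s,u_s,u_c)\Big)-\frac\epsilon2|u_c|_2^2,$$
$$\dot{\mathcal J}=\sum_{s=a,b}\Big(\dot T_{sss}(Uu_s,u_s,u_s)+\epsilon\dot T_{ssc}(Uu_s,u_s,u_c)\Big).$$
Then $\dot{\mathcal J}=O(h^2)$, and $\mathcal J+\dot{\mathcal J}$ is audible to order $h^{5/2}$. Put $\theta=M_a+M_b-\mathcal J$. Completing the square gives
$$\mathcal D:=\sum_s\big(M_s-J_s(u_s)\big)+\frac\epsilon2|u_c-Y_a-Y_b|_2^2=\theta+\epsilon\langle Y_a,Y_b\rangle .\tag{4.14}$$

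Let $\nu=\nu_{u_a}+\nu_{u_b}$, with centers $y_s$ for $V_h$ and $\tilde y_s$ for $\widetilde V_h$. Let $\ell=h^{-1/2}$. By (L1) and (L2), the part of $Y_s$ at distance more than $R+\ell$ from its center has norm at most $C\nu(R)+O(h^\infty)$. The two centers are at distance comparable to $1/h$. Hence
$$|\langle Y_a,Y_b\rangle|\le C\nu(R)+O(h^\infty),\qquad R\le h^{-2/3}.\tag{4.15}$$

For $V_h$, both $\mathcal D$ and $\nu(\ell)$ are $O(h^{3.8})$, so $\theta=o(h^2)$. By (4.1) and (4.11), $\dot{\mathcal J}=h^2\sum_sV_0(x_s)M_s'(0)+o(h^2)$. Consequently, for $\widetilde V_h$,
$$\theta=\dot{\mathcal J}-h^2\sum_sV_0(x_s)M_s'(0)+o(h^2)=O(h^2).\tag{4.16}$$

2. From here on all objects refer to $\widetilde V_h$. By Lemma 4.6, $T_{sss}(\tilde u_s,\tilde u_s,\tilde u_s)\to T_{sss}(u_s^*,u_s^*,u_s^*)$. So Lemma 4.2(v) applies. If $\eta<c_1$, then by (4.12) the center it provides stays within a bounded distance of $\tilde y_s$. Thus $\nu(\ell)\le2\eta^2$.

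   Lemma 4.2(ii), (4.14) and (4.15) now give, for $\ell\le R\le h^{-2/3}$,
$$\nu(R+\ell)\le C|\theta|+C(\epsilon+\eta)\nu(R)+O(h^{10}).$$
The constant $C$ does not depend on $\epsilon$ or $\eta$, and we require $C(\epsilon+\eta)\le1/2$. Iterating about $h^{-1/6}$ times, and using (4.14) and (4.15) again, we get
$$\nu(h^{-2/3})+\mathcal D\le C|\theta|+O(h^{10}).\tag{4.17}$$

3. By (4.16) and (4.17), $\mathcal D\to0$. By Lemma 4.2(i) and (4.12), $\tilde u_s(\cdot+\tilde y_s)$ converges to a maximizer along a subsequence. Also $\tilde u_c=Y_a+Y_b+o(1)$. Then (4.1), (4.11), (L2) and Lemma 4.7 give
$$\dot{\mathcal J}=h^2\sum_s\widetilde V_0(\tilde x_s)M_s'(0)+o(h^2)=h^2\sum_sV_0(x_s)M'_s(0)+o(h^2).$$
So (4.16) improves to $\theta=o(h^2)$. By (4.17), $\tilde u_c=Y_a+Y_b+o(h)$ and $\nu(h^{-2/3})=o(h^2)$.

   Finally $\tilde w_c=X_c\tilde u_c+O(h^2)$ by (4.5), and $X_c$ is the convolution with a Schwartz function. We take for $F_s$ the restriction of $X_cY_s$ to the ball of radius $3h^{-2/3}$ about $\tilde y_s$. ∎

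*End of the proof of Theorem 3.* Let $r=|x_i-x_j|$. We apply Lemma 4.4 to
$$\Phi(\mu)=\zeta_c(\mu)\,2\sqrt\mu\,\sin(2r\sqrt\mu/h).$$
Since $|\Phi^{(l)}|\le Ch^{-l}$, we have $Q_l=O(h^l)$. By Lemma 4.5 we may replace $w$ by $w_c$, with an error $O(h^5)$.

1. We show that $Q_1=o(h)$ for both potentials. In (4.4), $2\sqrt\mu=\rho+O(h^{3/2})$. So the multiplier is
$$\frac{2r}h\int_0^1\rho^{-1}\zeta_c(\rho^2/4)\cos(r\rho/h)\,dv+O(h^{-1/2}),\qquad\rho=|\xi+vq| .$$
The remainder contributes $O(h^{3/2})$. Since $|U_0|_{\mathcal W}=O(h^2)$, it suffices to show that
$$\int\rho^{-1}\zeta_c(\rho^2/4)\cos(r\rho/h)\,\widehat{w_c}(\xi)\widehat{w_c}(-\xi-q)\,d\xi\to0$$
uniformly in $q$ and $v$.

   Up to an arbitrarily small error in $L^2$, $w_c$ is a sum of two translates of fixed Schwartz functions. For such functions the claim follows from the dispersive estimate for the wave equation,
$$\sup_y\Big|\int e^{\pm ir|\xi|/h+iy\xi}G(\xi)\,d\xi\Big|\le Ch,$$
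valid for $G$ in a bounded subset of $C_0^\infty(\mathbb R^3\setminus0)$.

   It follows that the two values of
$$\mathcal I=\int\zeta_c(|\xi|^2/4)\sin(r|\xi|/h)\,|\widehat{w_c}|^2\,d\xi$$
differ by $o(h)$.

2. For $V_h$ we have $w_c=f_a(\cdot-y_i)+f_b(\cdot-y_j)+O(h^\infty)$, with $f_s=X_cY_s(u_s^*)$. By Lemma 4.2(iii), the functions $\widehat f_s$ are smooth, even, and positive on $\Sigma_c$.

   The two diagonal terms in $\mathcal I$ are $O(h^\infty)$. Let $G=\widehat f_a\widehat f_b$ and $\mathbf e=(x_i-x_j)/r$. Two integrations by parts in $\mathbf e\cdot\omega$ give
$$\int_{\mathbb S^2}G(\rho\omega)\cos(r\rho\,\mathbf e\cdot\omega/h)\,d\omega=\frac{4\pi h}{r\rho}G(\rho\mathbf e)\sin(r\rho/h)+O(h^2).$$
Hence
$$\mathcal I=\frac{4\pi h}r\int_0^\infty G(\rho\mathbf e)\,\rho\,d\rho+o(h),$$
and the integral is positive.

3. The convolution kernel of $\zeta_c(|D|^2/4)\sin(r|D|/h)$ is $O\big((1+||y|-r/h|)^{-p}\big)$ for every $p$. This operator is also bounded on $L^2$ uniformly in $h$. If $|\tilde x_i-\tilde x_j|\ne r$, Lemma 4.8 therefore gives $\widetilde{\mathcal I}=o(h)$, which contradicts steps 1 and 2.

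Thus $|\tilde x_i-\tilde x_j|=|x_i-x_j|$ for all $i,j$. There is then an isometry $\iota$ of $\mathbb R^3$ with $\iota x_i=\tilde x_i$, and Lemma 4.7 gives $\widetilde V_0(\iota x_i)=V_0(x_i)$. ∎

## 5. Appendix: proof of Lemma 4.2

We drop the index $a$ from $J_a,M_a,Y_a,\Sigma_a$, and allow $\epsilon=0$. The functional $J$ is the sum of a cubic local form and a nonnegative quartic local form. Hence
$$J(f)\le M|f|_2^3\qquad\text{if }|f|_2\le1 .\tag{5.1}$$
Also $M$ is bounded below by its value at $\epsilon=0$.

(i) By (L1), $|\Pi u_k|_\infty$ is bounded below. After translations, a subsequence therefore has a weak limit $u\ne0$. By (L3), $J(u_k)=J(u)+J(u_k-u)+o(1)$. Then (5.1) gives
$$1\le|u|_2^3+(1-|u|_2^2)^{3/2}.$$
So $|u|_2=1$, and the convergence is strong.

(ii) Write $u=u_{\rm in}+u_{\rm out}$, cutting at the radius $R+\ell$. Each term of $J(u)-J(u_{\rm in})$ contains a factor $u_{\rm out}$. By (L2), the other factors may be restricted to the complement of the ball of radius $R$, at the cost $C_p\ell^{-p}$. By (L1) and (5.1),
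$$J(u)\le M\big(1-\nu_u(R+\ell)\big)+C\nu_u(R)^{3/2}+C_p\ell^{-p}.$$

(iii) For a maximizer, (ii) gives $\nu_u(2R)\le C\nu_u(R)^{3/2}+C_pR^{-p}$. As $\nu_u(R)\to0$, it follows that $\nu_u(R)=O(R^{-p})$ for all $p$. So $\widehat u$ is smooth. The Euler–Lagrange equation reads
$$\gamma\langle u,f\rangle=3T_{aaa}(u,u,f)+2\epsilon T_{aac}(u,f,Y(u)),\tag{5.2}$$
with $\gamma=3T_{aaa}(u,u,u)+2\epsilon|Y(u)|_2^2\ge3M$. It shows that $|\widehat u|\le C\chi_a(|\xi|^2/4)$.

All multipliers are nonnegative, so replacing $\widehat u$ by $|\widehat u|$ gives another maximizer. Assume now that $\widehat u\ge0$. The set $S=\{\widehat u>0\}\subset\Sigma$ is open and symmetric, and (5.2) gives $(S+S)\cap\Sigma\subset S$.

For small $\epsilon$ we have $T_{aaa}(u,u,u)>0$, so $S$ contains three vectors $\xi_1,\xi_2,\xi_3$ with sum zero. Choose $r>0$ with $B(\xi_j,r)\subset S$ and $B(\xi_j,2r)\subset\Sigma$ for all $j$. Call a rotation $O$ *good* if $B(O\xi_j,r)\subset S$ for all $j$. If $O$ is good, adding two of these balls shows that $B(O\xi_j,2r)\subset S$ for all $j$. So all rotations within distance $r/2$ of $O$ are good. Since $SO(3)$ is connected, every rotation is good.

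Thus $S$ contains the sphere of radius $|\xi_1|$. Every point of $\Sigma$ is a sum of two points of this sphere, so $S=\Sigma$.

(iv) For a sensor $a$ the quantity is positive by (iii), and does not depend on $\epsilon$. Let $a$ be an anchor and let $\epsilon\to0$ along a sequence. The $u_a^*$ form a maximizing sequence for the problem with $\epsilon=0$. By (i), translates of a subsequence converge to a maximizer $u$ of that problem. Since $\widehat{u_a^*}\ge0$, we get $\widehat{u_a^*}\to|\widehat u|$ in $L^2$. By the proof of (iii), $|\widehat u|>0$ on $\Sigma$. So $T_{ssa}(u_s^*,u_s^*,u_a^*)$ has a positive limit along the subsequence, which proves (iv).

(v) The hypothesis implies that $T_{aaa}(u,u,u)$ is within $C\epsilon$ of its maximum on the unit sphere. The claim follows by contradiction from (i) with $\epsilon=0$. ∎
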